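\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\HH}{{\rm H}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bF}{\mathbf{F}}

\begin{document}
\title{A Helly-type theorem for the homology of intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a finite family of sets of dimension at most $d$ which are definable in an o-minimal
structure over the reals, or open in a manifold, or subcomplexes of a CW complex.
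Suppose that every intersection of at most $N$ members has Betti numbers at most $b_0,\ldots,b_d$,
where $N=O(Bd^2\log d)$ and $B=b_0+\cdots+b_d$.
We prove that the intersection of the whole family then has the same homology as one of these small
intersections. Thus every homological condition that bounds the Betti numbers obeys a Helly-type
theorem. The number $N$ cannot be smaller than $B(d+1)$.
It follows that the Betti numbers of intersections are either bounded or grow at least linearly with
the number of sets. The proof also bounds the Helly number of arbitrary sets in $\Real^d$ by a
polynomial in both the dimension and the Betti numbers of their intersections.
\end{abstract}
\maketitle

\section{Introduction}
Basu, Gabrielov and Vorobjov \cite{BGV} proved a Helly-type theorem whose conclusion describes the
intersection. If all intersections of at most $n+1$ members of a finite family of definable subsets of
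$\Real^n$ are non-empty graphs of monotone maps, then so is the intersection of the whole family, and
its dimension is the least dimension of these small intersections.

Graphs of monotone maps are cells. Once the small intersections have non-trivial topology, one expects
this topology to accumulate. The Mayer--Vietoris inequalities, for instance, bound the Betti numbers of
the whole intersection only by a power of the number of sets.
We show that nothing accumulates, provided that the Betti numbers stay bounded up to an explicit number
of sets. The homology of the whole intersection is then already present in a small subfamily.

\begin{notation}
Throughout, $I=\{1,\ldots,s\}$ and $\cF=(\bF_i)_{i\in I}$ is a family of subsets of a topological space.
For $J\subset I$ we write $\cF_J=\bigcap_{j\in J}\bF_j$, and $\cF_\emptyset$ is the ambient space.
Homology is singular and unreduced, with coefficients in an arbitrary fixed field, and
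$\beta_q=\dim\HH_q$. Logarithms are to base $2$.
We call $\cF$ \emph{tame of dimension $d$} in each of the following cases.
\begin{itemize}
\item[(a)] The $\bF_i$ are subsets of some $\Real^n$, of dimension at most $d$, definable in an
o-minimal structure over the reals (for example, semi-algebraic). They need not be open or closed.
\item[(b)] The $\bF_i$ are open subsets of a topological $d$-manifold.
\item[(c)] The $\bF_i$ are subcomplexes of a CW complex of dimension at most $d$.
\end{itemize}
\end{notation}

The classical result concerns acyclic sets, that is, sets with the homology of a point.

\begin{theorem}[Helly \cite{Helly}]
Let the $\bF_i$ be open in $\Real^d$. If $\cF_J$ is acyclic for every non-empty $J\subset I$ with
$\card J\le d+1$, then $\cF_I$ is acyclic.
\end{theorem}

Our main theorem allows arbitrary homology.

\begin{theorem}\label{the:main}
Let $\cF$ be tame of dimension $d$. Let $b_0,\ldots,b_d$ be non-negative integers with sum $B\ge1$, and put
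$$N=N(d,B)=50\,B\,(d+1)^2\log(2d+2).$$
Suppose that $\beta_q(\cF_J)\le b_q$ for $0\le q\le d$ and for every non-empty $J\subset I$ with
$\card J\le N$. Then there is a non-empty $J\subset I$ with $\card J\le N$ such that the inclusion
$\cF_I\subset\cF_J$ induces an isomorphism in homology.
\end{theorem}

In particular, the bounds $\beta_q\le b_q$ pass to all intersections. So does any homological property
shared by the small intersections, such as being non-empty, having exactly $k$ components, or having a
given cohomology ring. The theorem is false with any number smaller than $B(d+1)$ in place of $N$
(Example~\ref{ex:linear}). Hence $N$ is optimal up to a factor $O(d\log d)$, which we do not know how to remove.

One may also ask that the homology stay unchanged while the remaining sets are added, in any order.
This has a price.

\begin{theorem}\label{the:stable}
Under the hypotheses of Theorem~\ref{the:main}, there is a non-empty $J\subset I$ with
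$$\card J\le 5\,B\,(d+1)^2\log(2s)$$
such that $\cF_K\subset\cF_J$ induces an isomorphism in homology whenever $J\subset K\subset I$.
\end{theorem}

Here the dependence on $s$ cannot be avoided. Some families require $\Omega(Bd\log s)$ sets, and others
require $Bd^{2-o(1)}$ sets (Example~\ref{ex:stable}).

We give three consequences. The first concerns the homological shatter function, slow growth of which is
studied in \cite{Bin,ABG}. For tame families, when all Betti numbers are counted, slow growth does not occur.

\begin{corollary}\label{cor:gap}
Consider a possibly infinite family whose finite subfamilies are tame of dimension $d$.
Let $\Psi(m)$ be the supremum of $\beta_0+\cdots+\beta_d$ over the intersections of between $1$ and $m$ members.
Then either $\Psi$ is bounded, or
$$\Psi(m)>\frac{m}{50(d+1)^3\log(2d+2)}\qquad\text{for all } m\ge1 .$$
\end{corollary}

The second is a form of the theorem of \cite{BGV}, and of Katchalski's theorem on dimensions of
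intersections of convex sets \cite{Katchalski}, which assumes neither monotonicity nor convexity.

\begin{corollary}\label{cor:manifold}
Let the $\bF_i$ be definable, of dimension at most $d$. Suppose that $\cF_J$ is an acyclic topological
manifold without boundary for every non-empty $J$ with $\card J\le N(d,d+2)$.
Then $\cF_I$ is an acyclic homology manifold, and its dimension is the least dimension of these $\cF_J$.
\end{corollary}

The third comes from the proof of Theorem~\ref{the:main}, and needs no tameness.

\begin{corollary}\label{cor:arbitrary}
Let the $\bF_i$ be arbitrary subsets of $\Real^d$ with $\beta_q(\cF_J)\le b_q$ for $0\le q\le d$ and all
non-empty $J\subsetneq I$, and let $B=b_0+\cdots+b_d\ge1$.
If every $N(d,B)$ or fewer members have a common point, then $\cF_I\ne\emptyset$.
\end{corollary}

\begin{remark}
Earlier Helly-type theorems for topologically non-trivial intersections mostly ask whether $\cF_I$ is
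empty; see the survey \cite{PP}. Amenta \cite{Amenta}, Kalai and Meshulam \cite{KM}, and Colin de
Verdi\`ere, Ginot and Goaoc \cite{CGG} obtained the sharp Helly number $b(d+1)$ when all intersections
consist of at most $b$ convex, contractible or acyclic pieces.
Extending work of Matou\v{s}ek \cite{Matousek}, Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and Wagner \cite{GPPTW}
bounded the Helly number of arbitrary sets in $\Real^d$ whose intersections have mod $2$ Betti numbers at
most $b$ in degrees below $\lceil d/2\rceil$. Pat\'akov\'a \cite{Patakova} did the same for the Radon number.
These two bounds come from iterated applications of Ramsey's theorem.
Pat\'ak \cite{Patak} reduced them to $O(b^{2d+3})$ when the relevant homology of positive degree vanishes.
Corollary~\ref{cor:arbitrary} is polynomial in the dimension as well, but it assumes bounds in all degrees
up to $d$, so it does not contain the theorem of \cite{GPPTW}.

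For conclusions about the structure of $\cF_I$, the closest results we know are Helly's theorem above,
\cite{BGV}, and a theorem of Menara \cite{Menara}. Answering a question of Kalai, Menara showed that the
property of having exactly two convex components passes from small intersections to the whole one.
Theorem~\ref{the:main} answers the homological form of this question in general.

We borrow two ideas. The construction of chains inside prescribed intersections goes back to
\cite{Matousek,GPPTW}. The exchange argument in Lemma~\ref{lem:halving} is Clarkson's sampling technique
\cite{Clarkson,GW}, and a similar halving is used for Boolean functions in \cite{KLMY}.
\end{remark}

\section{Proof of Theorem \ref{the:main}}
We first reduce case (a) to case (c). By the triangulation theorem \cite[Chapter~8]{Dries}, we may assume
that each $\bF_i$ is a union of open simplices of a finite complex of dimension at most $d$.
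For such a union $E$, let $E'$ be the full subcomplex of the barycentric subdivision spanned by the
barycenters of the simplices in $E$. Then $E'\subset E$, and shrinking the other barycentric coordinates
linearly to zero is a deformation retraction of $E$ onto $E'$.
Since $(E_1\cap E_2)'=E_1'\cap E_2'$, we may replace each $\bF_i$ by $\bF_i'$.

\begin{definition}
For $A\subset I$, let $C_A$ be the chain complex of $\cF_A$, cellular in case (c) and singular otherwise.
For $T\subset I$ put
$$C_A^T=C_A\Big/\sum_{j\in T}C_{A\cup\{j\}},$$
and write $C_A^i$ for $C_A^{\{i\}}$.
The \emph{support} of a cell, or of a singular simplex, is the set of all $j$ such that it does not lie in $\bF_j$.
\end{definition}

The cells or simplices whose supports contain $T$ and miss $A$ form a basis of $C_A^T$.
Thus $C_{A'}^T$ is a subcomplex of $C_A^T$ when $A\subset A'$, and $C_A^{T'}$ is a quotient of $C_A^T$ when
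$T\subset T'$. Unnamed maps are these inclusions and projections.
Note that $C_A^T=0$ if $T$ meets $A$, and that $\HH_*(C_A^i)=\HH_*(\cF_A,\cF_{A\cup\{i\}})$.

Tameness enters only through the equality
\begin{equation}\label{eq:dim}
\HH_q(C_A^T)=0\qquad\text{for } q>d .
\end{equation}
In case (c) this is clear. In case (b), by subdivision of singular simplices, the group is the homology of
the manifold $\cF_A$ relative to its open subset $\bigcup_{j\in T}\cF_{A\cup\{j\}}$. It vanishes above
degree $d$ by \cite[VIII.3.3]{Dold}.

Call $A\subset I$ \emph{admissible} if $\beta_q(\cF_A)\le b_q$ for $0\le q\le d$.
Put $c_q=b_q+b_{q-1}$, where $b_{-1}=0$, so that $c_0+\cdots+c_d\le2B$.

The aim is to find, in a large family, an index $i$ with $\HH_*(C^i_{I\setminus\{i\}})=0$.
The first three lemmas show that, after intersecting with a few more members, most relative homology
classes die on return to the earlier intersection. The last two turn this into the required vanishing.

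\begin{lemma}\label{lem:count}
Let $A,R\subset I$ be disjoint, and let every set between $A$ and $A\cup R$ be admissible.
Call $T\subset R$ \emph{visible in degree $q$} if the map
$$\HH_q(C^T_{A\cup(R\setminus T)})\to\HH_q(C^T_A)$$
is non-zero.
\begin{enumerate}
\item For each $q\le d$, at most $c_q$ singletons are visible in degree $q$.
\item For each $t\ge1$, at most $(2e)^tB$ sets of cardinality $t$ are visible in some degree $q\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a partition $R=R_1\sqcup\cdots\sqcup R_t$, and put $M=C_A/\sum_l C_{A\cup R_l}$.
Call $T\subset R$ a transversal if it has exactly one element in each $R_l$.
If $j$ is that element, then $\{j\}\subset R_l\subset(R\setminus T)\cup\{j\}$. Hence there are chain maps
$$\bigoplus_T C^T_{A\cup(R\setminus T)}\longrightarrow M\longrightarrow\bigoplus_T C^T_A ,$$
both sums being over transversals. The composite is diagonal. Indeed, a transversal $T'\ne T$ contains some
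$j\in R\setminus T$, and chains in $\bF_j$ are zero in $C_A^{T'}$.
Therefore at most $\dim\HH_q(M)$ transversals are visible in degree $q$.

For $t=1$ we have $\HH_q(M)=\HH_q(\cF_A,\cF_{A\cup R})$, which has dimension at most $c_q$. This proves (1).

In general, the exact sequence
$$0\to C_{A\cup R_t}\Big/\sum_{l<t}C_{A\cup R_t\cup R_l}\to C_A\Big/\sum_{l<t}C_{A\cup R_l}\to M\to0$$
and induction on $t$ give $\sum_{q\le d}\dim\HH_q(M)\le2^tB$.
Now assign the elements of $R$ to the $t$ parts independently and uniformly.
A given set of cardinality $t$ becomes a transversal with probability $t!/t^t\ge e^{-t}$, and (2) follows.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $A\subset I$, $r\ge0$ and $t\ge1$ satisfy $\card A+r+t\le s$. Suppose that all supersets of $A$ with at
most $\card A+r+t$ elements are admissible. Then there is $A'\supset A$ with $\card A'=\card A+r$ for which
the number of sets $T$ of cardinality $t$, such that
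$$\HH_q(C^T_{A'})\to\HH_q(C^T_A)$$
is non-zero for some $q\le d$, is at most $B\bigl(2es/(r+1)\bigr)^t$.
\end{lemma}

\begin{proof}
Let $u=s-\card A$, and count the pairs $(A',T)$ with a non-zero map.
In such a pair $T$ misses $A'$, and is visible in $R=(A'\setminus A)\cup T$. The sets $R$ and $T$ determine $A'$.
By Lemma~\ref{lem:count}(2) there are at most $\binom{u}{r+t}(2e)^tB$ pairs.
There are $\binom ur$ sets $A'$, and $\binom{u}{r+t}/\binom ur\le(s/(r+1))^t$.
\end{proof}

\begin{definition}
A \emph{test} is a pair $(i,J)$ with $i\in I$, $J\subset I\setminus\{i\}$ and $\card J\le d$.
For $A\subset A'$, the test \emph{survives from $A'$ to $A$ in degree $q$} if the map
$$\HH_q(C^i_{A'\cup J})\to\HH_q(C^i_{A\cup J})$$
is non-zero.
\end{definition}

A test that survives from $A'$ to $A$ has $i\notin A'$. It also survives to $A$ from every set between $A$ and $A'$.

\begin{lemma}\label{lem:halving}
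Let $0\le q\le d$. Suppose that all supersets of $A$ with at most $\card A+(2c_q+1)(d+1)$ elements are admissible.
For every set $\mathcal P$ of tests and every integer $h\ge1$ there is $A'\supset A$ with
$$\card A'\le\card A+2c_q(d+1)h$$
such that at most $2^{-h}\card\mathcal P$ tests in $\mathcal P$ survive from $A'$ to $A$ in degree $q$.
\end{lemma}

\begin{proof}
If $c_q=0$, then $\HH_q(C^i_{A\cup J})=0$ for every test, and $A'=A$ will do.
So let $c_q>0$ and $\mathcal P\ne\emptyset$. It suffices to treat $h=1$, since we can apply that case again,
with the same $A$, to the surviving tests, and take the union of the sets obtained.

Let $m=2c_q$. Choose tests $(i_1,J_1),\ldots,(i_m,J_m)$ from $\mathcal P$ independently and uniformly, and put
$$Z_l=\bigcup_{k\ne l}\bigl(J_k\cup\{i_k\}\bigr).$$
Let $L$ be the set of all $l$ such that $(i_l,J_l)$ survives from $A\cup Z_l$ to $A$. We claim that $\card L\le c_q$.

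Put $A^*=A\cup\bigcup_{l\in L}J_l$ and $R=\{i_l\mid l\in L\}$.
For $l\in L$ we have $i_l\notin A\cup Z_l\cup J_l$. So the elements $i_l$, $l\in L$, are distinct and lie outside $A^*$. Moreover,
$$A\cup J_l\ \subset\ A^*\ \subset\ A^*\cup(R\setminus\{i_l\})\ \subset\ A\cup Z_l\cup J_l .$$
The non-zero map expressing the survival of $(i_l,J_l)$ therefore factors through
$$\HH_q(C^{i_l}_{A^*\cup(R\setminus\{i_l\})})\to\HH_q(C^{i_l}_{A^*}).$$
Thus all singletons in $R$ are visible in degree $q$, and Lemma~\ref{lem:count}(1) proves the claim.

By symmetry, $m\in L$ with probability at most $c_q/m=1/2$. The last test is independent of $Z_m$.
Hence, for some value of $Z_m$, at most half of $\mathcal P$ survives from $A'=A\cup Z_m$ to $A$.
\end{proof}

\begin{definition}
Fix $i\in I$ and a cycle $z$ of degree $p$ in $C^i_{I\setminus\{i\}}$.
Let $A\subset I\setminus\{i\}$, and let $\Sigma$ be a family of subsets of $I$ that is closed under taking subsets.
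A \emph{filling of $z$ over $A$ on $\Sigma$} is a collection of chains $y_T\in C_A^T$ of degree $p+\card T$,
one for each $T\in\Sigma$ containing $i$, such that
$$\partial y_T=(\delta y)_T\quad\text{in } C_A^T .$$
Here $(\delta y)_{\{i\}}=z$, and if $T\setminus\{i\}$ consists of $j_1<\cdots<j_m$ with $m\ge1$, then
$$(\delta y)_T=\sum_{l=1}^m(-1)^{l-1}y_{T\setminus\{j_l\}} .$$
\end{definition}

A filling over $A$ is also a filling over every subset of $A$.
Suppose that $i\in T$ and that all proper subsets of $T$ containing $i$ belong to $\Sigma$.
Then $(\delta y)_T$ is a cycle in $C_A^T$ of degree $p+\card T-1$.
For $\card T=2$ this holds because $z$ maps to zero in $C_A^T$, and for $\card T>2$ because $\delta^2=0$.
The filling extends to $T$ as soon as this cycle is a boundary.

\begin{lemma}\label{lem:cube}
Let $\Sigma$ be closed under taking subsets, with members of cardinality at most $d+1$, and let
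$$A_d\subset A_{d-1}\subset\cdots\subset A_{-1}\subset I\setminus\{i\}.$$
Suppose that, for $0\le q\le d$, no test $(i,J)$ with $J\cup\{i\}\in\Sigma$ survives from $A_{q-1}$ to $A_q$ in degree $q$.
Then every cycle $z$ in $C^i_{I\setminus\{i\}}$ has a filling over $A_d$ on $\Sigma$.
\end{lemma}

\begin{proof}
Put $A_q=A_d$ for $q>d$. By \eqref{eq:dim}, the hypothesis then holds for all $q\ge0$.
Let $p$ be the degree of $z$. Consider the pairs $J\subset K\subset I\setminus\{i\}$ with $K\cup\{i\}\in\Sigma$,
viewed as faces of a cube, and let $j_1<\cdots<j_m$ be the elements of $K\setminus J$.
By induction on $m$ we choose chains
$$w(J,K)\in C^i_{A_{p+m}\cup J}$$
of degree $p+m+1$, such that $\partial w(J,J)=z$ and, for $m\ge1$,
$$\partial w(J,K)=\sum_{l=1}^m(-1)^{l-1}\bigl(w(J,K\setminus\{j_l\})-w(J\cup\{j_l\},K)\bigr).$$
The prescribed boundary has degree $p+m$ and lies in $C^i_{A_{p+m-1}\cup J}$.
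It is a cycle: for $m=1$ its boundary is $z-z$, and for $m>1$ this is the identity $\partial^2=0$ in the cube.
Since $(i,J)$ does not survive in degree $p+m$, this cycle bounds in $C^i_{A_{p+m}\cup J}$. So $w(J,K)$ exists.

Let $y_{K\cup\{i\}}$ be the image of $w(\emptyset,K)$ in $C_{A_d}^{K\cup\{i\}}$.
For $j\in K$ the chain $w(\{j\},K)$ lies in $C^i_{A_d\cup\{j\}}$, so its image is zero. Hence $y$ is a filling.
\end{proof}

\begin{lemma}\label{lem:descent}
If $z$ has a filling over some $A\subset I\setminus\{i\}$ on the family of all subsets of $I$ of cardinality at most $d+1$,
then $z$ is a boundary in $C^i_{I\setminus\{i\}}$.
\end{lemma}

\begin{proof}
For $\card T\ge d+2$ the cycle $(\delta y)_T$ has degree greater than $d$.
So by \eqref{eq:dim} the filling extends to all subsets of $I$.

Let $Y_t$ be the direct sum of the $C_A^T$ with $i\in T$ and $\card T=t$, and let $y_t\in Y_t$ be the corresponding part of $y$.
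The sequence
$$Y_1\xrightarrow{\ \delta\ }Y_2\xrightarrow{\ \delta\ }Y_3\xrightarrow{\ \delta\ }\cdots$$
splits, as a sequence of vector spaces, into one summand for each cell or simplex. If its support is $S$, the
summand is the augmented cochain complex of the simplex with vertex set $S\setminus\{i\}$, which is exact unless $S=\{i\}$.
Thus the sequence is exact at $Y_t$ for $t\ge2$, and the kernel of the first map is $C^i_{I\setminus\{i\}}$.

Suppose that $t\ge2$ and $y_{t'}=0$ for all $t'>t$. Then $\delta y_t=\partial y_{t+1}=0$, so $y_t=\delta w$ for some $w\in Y_{t-1}$.
Replace $y_t$ by $0$ and $y_{t-1}$ by $y_{t-1}-\partial w$. The result is again a filling, because
$\delta(y_{t-1}-\partial w)=\partial y_t-\partial\delta w=0$.
By descending induction we may assume that $y_t=0$ for all $t\ge2$.
Then $\delta y_1=0$, so $y_1\in C^i_{I\setminus\{i\}}$, and $\partial y_1=z$.
\end{proof}

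\begin{proof}[Proof of Theorem \ref{the:main}]
We use induction on $s$. For $s\le N$ take $J=I$. Let $s>N$.
By the induction hypothesis, applied to the subfamilies, every non-empty proper subset of $I$ is admissible.
It suffices to find $i\in I$ with $\HH_*(C^i_{I\setminus\{i\}})=0$.
Indeed, $\cF_I\subset\cF_{I\setminus\{i\}}$ then induces an isomorphism in homology, and the induction hypothesis
applies to $I\setminus\{i\}$.

Put $D=d+1$ and $Q=BD^2\log(2D)$, so that $s>50Q$. We find $i$ in four steps.

\begin{enumerate}
\item
We first select a small family $\Sigma$. Let $r=\lfloor s/(4D)\rfloor$.
Starting from $E_D=\{1\}$, apply Lemma~\ref{lem:sparse} for $t=D,D-1,\ldots,1$ to obtain
$$E_D\subset E_{D-1}\subset\cdots\subset E_0,\qquad\card E_0\le1+s/4 .$$
All sets required to be admissible have at most $1+s/4+D<s$ elements.
Let $P_t$ consist of the sets $T$ of cardinality $t$ for which
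$\HH_q(C^T_{E_{t-1}})\to\HH_q(C^T_{E_t})$ is non-zero for some $q\le d$. The lemma gives
$$\card P_t\le B(8eD)^t\le B(22D)^t .$$
Let $\Sigma$ be the family of all subsets of members of $P_1\cup\cdots\cup P_D$, and let $\mathcal P$ be the
set of tests $(i,J)$ with $J\cup\{i\}\in\Sigma$.
A set of cardinality $t$ accounts for $t2^{t-1}\le3^t$ tests. Hence
$$\card\mathcal P\le B\sum_{t=1}^D(66D)^t\le B(128D)^D .$$

\item
Next we eliminate almost all of these tests. Let $h=\lceil D\log(128D)\rceil$, so that $h\le8D\log(2D)$.
Starting from $A_d=E_0$, apply Lemma~\ref{lem:halving} for $q=d,d-1,\ldots,0$ to obtain
$$A_d\subset A_{d-1}\subset\cdots\subset A_{-1}$$
such that at most $B$ tests in $\mathcal P$ survive from $A_{q-1}$ to $A_q$ in degree $q$. We have
$$\card A_{-1}\le1+s/4+4BDh\le1+s/4+32Q .$$
All sets required to be admissible have at most $1+s/4+32Q+D\le s/4+34Q<s$ elements.

\item
We now choose $i$. At most $DB$ indices occur as first entries of the surviving tests, and
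$\card A_{-1}+DB\le s/4+34Q<s$. So there is an index $i\notin A_{-1}$ which is not one of them.
Let $z$ be any cycle in $C^i_{I\setminus\{i\}}$. By Lemma~\ref{lem:cube}, it has a filling over $E_0$ on $\Sigma$.

\item
It remains to extend the filling. Let $\Sigma_t$ consist of $\Sigma$ and all subsets of $I$ of cardinality at most $t$.
Suppose that $1\le t\le D$ and that $z$ has a filling over $E_{t-1}$ on $\Sigma_{t-1}$; for $t=1$ this is step (3).
Let $T\notin\Sigma$ contain $i$ and have cardinality $t$. Then $T\notin P_t$.
The cycle $(\delta y)_T$ in $C^T_{E_{t-1}}$ bounds in $C^T_{E_t}$, by the definition of $P_t$ if its degree is at
most $d$, and by \eqref{eq:dim} otherwise. Hence $z$ has a filling over $E_t$ on $\Sigma_t$.
For $t=D$ this is a filling on all sets of cardinality at most $d+1$.
\end{enumerate}
By Lemma~\ref{lem:descent}, $z$ is a boundary in $C^i_{I\setminus\{i\}}$. Since $z$ was arbitrary, the theorem follows.
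\end{proof}

\section{Proofs of Theorem \ref{the:stable} and the corollaries}

\begin{proof}[Proof of Theorem \ref{the:stable}]
By Theorem~\ref{the:main}, all non-empty subsets of $I$ are admissible. There are at most $s^{d+1}$ tests.
Let $h=\lfloor(d+1)\log s\rfloor+1$. Starting from $A_d=\{1\}$, apply Lemma~\ref{lem:halving} to the set of all
tests for $q=d,\ldots,0$. We obtain $A_d\subset\cdots\subset A_{-1}$ such that no test survives from $A_{q-1}$ to
$A_q$ in degree $q$. The set $J=A_{-1}$ satisfies
$$\card J\le1+4B(d+1)h\le5B(d+1)^2\log(2s).$$
Let $J\subset K\subset I$ and $i\in I\setminus K$. Lemmas~\ref{lem:cube} and \ref{lem:descent}, applied to the
subfamily indexed by $K\cup\{i\}$, give $\HH_*(\cF_K,\cF_{K\cup\{i\}})=0$.
Adding indices to $J$ one at a time proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Suppose that the inequality fails for some $m$. If $\Psi(m)=0$, all members are empty.
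Otherwise take $b_0=\cdots=b_d=\Psi(m)$. Then $N\le m$, and Theorem~\ref{the:main} gives $\Psi(m')\le\Psi(m)$ for all $m'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifold}]
By Theorem~\ref{the:main}, $\cF_I$ is acyclic. Fix $x\in\cF_I$. Let $S$ be a sphere centered at $x$, so small that
$\cF_J\cap S$ is the link of $x$ in $\cF_J$ for every non-empty $J$; see the local conic structure theorem in
\cite[Chapter~9]{Dries}.
If $\card J\le N(d,d+2)$, this link has the homology of a sphere of dimension $\dim\cF_J-1$, the $(-1)$-sphere being empty.
Apply Theorem~\ref{the:main} to the sets $\bF_i\cap S$, with $b_0=2$ and $b_1=\cdots=b_d=1$.
For one such $J$, the local homology of $\cF_I$ at $x$ is that of $\Real^m$, where $m=\dim\cF_J$.
This forces $\dim\cF_I\ge m$. But $\cF_I$ lies in every $\cF_{J'}$, so $m=\dim\cF_I$, and $m$ is the least of the
dimensions in question.
\end{proof}

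\begin{proof}[Proof of Corollary \ref{cor:arbitrary}]
Suppose that $\cF_I=\emptyset$. Passing to a minimal subfamily with empty intersection, we may assume that
$\cF_{I\setminus\{i\}}\ne\emptyset$ for all $i$, and then $s>N$. We use singular chains.
Lemmas~\ref{lem:count}, \ref{lem:sparse} and \ref{lem:halving} do not rely on \eqref{eq:dim}.
For a cycle $z$ of degree $0$, neither do Lemma~\ref{lem:cube} and step (4), since all cycles met there have degree at most $d$.
So steps (1)--(4) give an index $i$ such that a point $z\in\cF_{I\setminus\{i\}}$ has a filling $y$ on all sets of
cardinality at most $d+1$.

Represent the $y_T$ by singular chains in $\Real^d$. Only finitely many singular simplices occur in $z$, the $y_T$
and the $\partial y_T$. Let $K_j$ be the union of the images of those that lie in $\bF_j$.
The compact sets $K_j\subset\bF_j$ have no common point, so they have open neighbourhoods $O_j$ with no common point.
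Each $\partial y_T-(\delta y)_T$ is a sum of chains in the sets $K_j$ with $j\in T$.
Hence the same chains form a filling of $z$ over $\emptyset$ for the tame family $(O_j)_{j\in I}$.
By Lemma~\ref{lem:descent}, the point $z$ is a boundary in $\bigcap_{j\ne i}O_j$, which is impossible.
\end{proof}

\section{Lower bounds}

\begin{example}[cf.\ Larman \cite{Larman}]\label{ex:linear}
Take $B$ disjoint $d$-simplices. For each of the $B(d+1)$ vertices $i$, let $\bF_i$ be the subcomplex spanned by
the other vertices. Every intersection consists of at most $B$ disjoint simplices, and only $\cF_I$ is empty.
So in Theorem~\ref{the:main} one needs $N\ge B(d+1)$.
The same construction, applied to the $q$-skeleton of one large simplex, shows that none of the bounds $b_q$ can be omitted.
\end{example}

\begin{example}
The field of coefficients cannot be replaced by $\mathbb Z$. Let $p_1,\ldots,p_s$ be distinct primes.
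Glue the mapping cylinders of maps $S^1\to S^1$ of degrees $p_1,\ldots,p_s$ along their source circles, and let
$\bF_i$ be the union of that circle and all cylinders except the $i$-th.
Every $\cF_J$ has the integral homology of a circle. However, $\cF_I\subset\cF_J$ induces multiplication by
$\pm\prod_{j\notin J}p_j$ in degree $1$.
\end{example}

\begin{example}\label{ex:stable}
Consider finitely many pairs $(S_\alpha,T_\alpha)$ of disjoint subsets of $I$, with $S_\alpha\ne\emptyset$ and
$\card T_\alpha\le d$. Say that $J\subset I$ \emph{activates} $\alpha$ if $T_\alpha\subset J$ and $S_\alpha\cap J=\emptyset$.
Let $X_\alpha$ be the suspension of the simplex with vertex set $T_\alpha$, and glue the $X_\alpha$ together at one
suspension vertex $o$. Define the subcomplex $\bF_i$ as follows. It meets $X_\alpha$ in $\{o\}$ if $i\in S_\alpha$,
and otherwise in the subcomplex spanned by the vertices other than $i$.
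Then $\cF_J$ is homotopy equivalent to a finite set, consisting of $o$ and one point for each $\alpha$ activated by $J$.

If no set activates two indices, the hypotheses of Theorem~\ref{the:stable} hold with $B=b_0=2$.
A set $J$ as in its conclusion must meet every $S_\alpha$, since otherwise $J\cup T_\alpha$ activates $\alpha$,
whereas $I$ activates nothing. Here are two choices of pairs.

(i) We adapt the random tournaments of Erd\H{o}s \cite{Erdos}. Partition $I$ into blocks $T_1,\ldots,T_m$ of
cardinality $d\ge1$. For each pair $\{\alpha,\alpha'\}$ choose, independently and uniformly, an element of
$T_\alpha\cup T_{\alpha'}$. Put it into $S_\alpha$ if it lies in $T_{\alpha'}$, and into $S_{\alpha'}$ otherwise.
Then no set activates two indices.
Fix $J$ of cardinality $a=\lfloor\frac d2\log m\rfloor$. For the at least $m-a$ indices $\alpha$ with
$T_\alpha\cap J=\emptyset$, the events $S_\alpha\cap J=\emptyset$ are independent. Each has probability
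$$\prod_{\alpha'}\Bigl(1-\frac{\card(J\cap T_{\alpha'})}{2d}\Bigr)\ge2^{-a/d}\ge m^{-1/2}.$$
So the probability that some $J$ of cardinality $a$ meets every $S_\alpha$ is at most
$(dm)^a\exp(-(m-a)/\sqrt m)$. For fixed $d$ this tends to $0$ as $m\to\infty$, as does the probability that
some $S_\alpha$ is empty. Thus $\Omega(d\log s)$ sets may be needed.

(ii) Balodis, Ben-David, G\"o\"os, Jain and Kothari \cite{BBGJK} proved the following for infinitely many $d$.
There is a Boolean formula in disjunctive normal form, with at most $d$ literals in each term and no input
satisfying two terms, and there is an input $x$ on which it is false, such that at least $d^2/(\log d)^{O(1)}$
coordinates of $x$ must be fixed to force it to be false.
Encode an input by the set of coordinates where it agrees with $x$.
The terms become pairs $(S_\alpha,T_\alpha)$ as above, and a set meets every $S_\alpha$ exactly when fixing it forces
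the value false. Thus $d^{2-o(1)}$ sets may be needed.

Taking $B-1$ copies of either collection, on disjoint index sets, gives $b_0=B$ and multiplies the lower bound by $B-1$.
\end{example}

\begin{remark}
Theorem~\ref{the:main} extends to persistent homology. Let the $\bF_i$ be subcomplexes of a finite complex of
dimension at most $d$, filtered by subcomplexes $X_0\subset X_1\subset\cdots$.
Suppose that the barcode of $(\cF_J\cap X_k)_k$ has at most $b_q$ bars in degree $q$ whenever $1\le\card J\le N$.
Then a single $J$ with $\card J\le N$ makes $\cF_I\cap X_k\subset\cF_J\cap X_k$ an isomorphism in homology for all $k$.
Indeed, the number of bars is the minimal number of generators of a graded module over the polynomial ring in one variable.
It is additive on direct sums, subadditive on extensions, and does not increase on passing to submodules or quotients.
Lemma~\ref{lem:count} uses no other property of dimension. So Lemmas~\ref{lem:count}, \ref{lem:sparse} and
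\ref{lem:halving} hold with ``non-zero'' meaning ``non-zero for some $k$'', and the fillings are then constructed for each $k$ separately.
\end{remark}

\end{document}
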